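\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title{Monopoles of Higher Charge on Asymptotically Conical $G_2$ and Calabi--Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
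We construct monopoles of large mass on asymptotically conical $G_2$ and Calabi--Yau manifolds from unobstructed Fueter sections of the bundle of charge $k$ monopoles over a compact coassociative or special Lagrangian submanifold. This is the gluing construction conjectured by Donaldson and Segal, for every $k$. As an application, we show that the Stenzel metric on $T^*S^3$ carries Calabi--Yau monopoles of every charge.
\end{abstract}

\section{Introduction}

Much of what is known about gauge theory on non-compact manifolds of special holonomy comes from spherical symmetry. Clarke \cite{C} constructed instantons on the manifolds of Bryant and Salamon \cite{BS} by modelling them on the basic instanton in each fibre of a vector bundle, and Lotay and Oliveira \cite{LO} showed that the $G_2$ examples concentrate along the zero section. In the same way, Oliveira \cite{O1,O2} obtained monopoles on $\Lambda^2_-S^4$, $\Lambda^2_-\mathbb{CP}^2$ and $T^*S^3$ from the basic monopole on $\R^3$. Here we study what happens when the solution in the fibres has higher charge. An $SU(2)$ monopole of charge $k>1$ is never spherically symmetric, so it must be allowed to vary from fibre to fibre.

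Let $X$ be an asymptotically conical $G_2$-manifold with $4$-form $\Theta=*\varphi$, or an asymptotically conical Calabi--Yau $3$-fold with $\Theta=\mathrm{Re}\,\Omega$. Write $n=7$ or $n=6$ for its dimension. A \emph{monopole} is a connection $A$ and a Higgs field $\Phi$ satisfying
\[
*(F_A\wedge\Theta)=d_A\Phi,\qquad\text{and also } F_A\wedge\omega^2=0\text{ if }n=6 .
\]
Its \emph{mass} is the limit of $|\Phi|$ at infinity.

Donaldson and Segal \cite[\S6.3]{DS} conjectured that monopoles of large mass correspond to the following data. The first is a compact submanifold $N$ calibrated by $\Theta$, with a multiplicity $k$. The second is an abelian monopole with a Dirac singularity of charge $k$ along $N$. The third is a family of charge $k$ monopoles on the normal spaces of $N$ that satisfies a non-linear Dirac equation, the Fueter equation. The Fueter sections supply the weights in their proposed relation between counts of monopoles and counts of calibrated submanifolds. Our first result constructs monopoles from these data, which are defined precisely in Section \ref{sec:data}.

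\begin{thm}\label{thm:main}
Let $N\subset X$ be a compact embedded submanifold calibrated by $\Theta$. Let $(B,f)$ be a Dirac monopole of charge $k\geq1$ along $N$, and let $\bA_1$ be an unobstructed Fueter section asymptotic to it. Then for every sufficiently large $m$ there is an irreducible $SO(3)$ monopole $(A_m,\Phi_m)$ on $X$ of mass $m$, with quadratic curvature decay and $d_{A_m}\Phi_m\in L^2$. As $m\to\infty$:
\begin{enumerate}
\item the measures $m^{-1}|d_{A_m}\Phi_m|^2\,\mathrm{vol}$ converge to $4\pi k$ times the volume measure of $N$;
\item on each normal space, dilated by $m$, the pair $(A_m,\Phi_m/m)$ converges in $C^1_{loc}$ to the monopole given by $\bA_1$;
\item away from $N$, the difference between $(A_m,\Phi_m)$ and the abelian monopole $(B,m+f)$ tends to zero in $C^1_{loc}$.
\end{enumerate}
If the data are invariant under a compact group $G$, it suffices that $\bA_1$ be unobstructed for $G$-invariant sections, and the monopoles are then $G$-invariant.
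\end{thm}

This is proved in Sections \ref{sec:approx}--\ref{sec:proof}. The invariant version gives examples of every multiplicity.

\begin{thm}\label{thm:stenzel}
Let $X=T^*S^3$ with the Stenzel metric. For every $k\geq1$ and every sufficiently large $m$, there is an irreducible $SU(2)$ Calabi--Yau monopole of mass $m$ on $X$, and as $m\to\infty$ these concentrate on the zero section with multiplicity $k$. The model in the normal directions can be any charge $k$ monopole on $\R^3$ which is an isolated fixed point, in the moduli space, of a closed subgroup of $SO(3)$.
\end{thm}

This is proved in Section \ref{sec:stenzel}. The models include an axially symmetric monopole of each charge, and the tetrahedral and octahedral monopoles of \cite{HMM}. The case $k=1$ is due to Oliveira \cite{O2}, for all masses. To our knowledge, no monopoles concentrating with multiplicity $k>1$ were previously known on any asymptotically conical $G_2$ or Calabi--Yau manifold.

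Recent work on the conjecture has mostly gone in the opposite direction. Fadel, Nagy and Oliveira \cite{FNO} described monopoles at infinity. Parise, Pigati and Stern \cite{PPS}, Li \cite{Li}, and Fadel and Oliveira \cite{FO} studied the cycles that arise as the mass diverges. The preprint \cite{LM} studies how the bubbles vary along a smooth limit of any multiplicity, and Fueter sections of monopole bundles are studied in \cite{EL}. Badran \cite{Ba} solved the second order Yang--Mills--Higgs equations near non-degenerate minimal submanifolds.

Our construction has most in common with those of Brendle \cite{Br} and Walpuski \cite{W1,W2} for instantons. From them we take the plan of treating the fibrewise zero modes with the Fueter operator. The difference is that monopoles have a long range abelian field. It enters the Fueter equation, and it makes the zero modes decay too slowly for the orthogonal projection onto them to be uniformly bounded in the natural norm. We use the norm $\|\nabla u\|^2+\|[\Phi,u]\|^2$ familiar from Taubes' work \cite{JT,T}, and avoid the projection by adding a term that gives the zero modes a mass.

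We do not treat obstructed Fueter sections, and we do not prove that every monopole of large mass arises in this way. Whether the zero sections of the Bryant--Salamon manifolds carry Fueter sections with $k>1$ is left open.

\section{Gauge theory on $G_2$ and Calabi--Yau manifolds}\label{sec:gauge}

Outside a compact set, the metric of $X$ converges with all derivatives, at a polynomial rate, to a cone with radial function $\rho$. The group $G$, which may be trivial, is a compact Lie group acting on $X$ and on all the bundles. It preserves $\varphi$ or $(\omega,\Omega)$, and acts on the end through the link. Our gauge fields live on oriented Euclidean bundles $E$ of rank $3$, with the cross product as Lie bracket.

The manifold $Z=X\times\R^{8-n}$ has a torsion-free $Spin(7)$-structure. We call the extra coordinate $t$ if $n=7$, and the extra coordinates $s,t$ if $n=6$. All fields are independent of them, and terms involving $s$ are to be omitted if $n=7$. Write
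\[
\bA=A+\Phi\,dt+\Psi\,ds,
\]
let $\bF$ be its curvature, and let $\nabla$ be its covariant derivative on $Z$. In particular $\nabla_t=[\Phi,\cdot\,]$. With suitable orientations, the equation $\pi_7\bF=0$ is the monopole equation if $n=7$. If $n=6$ it reads
\begin{equation}\label{eq:complex}
*(F_A\wedge\Theta)=d_A\Phi+Jd_A\Psi,\qquad \Lambda F_A=\pm[\Phi,\Psi].
\end{equation}
Solutions are Yang--Mills, so $\nabla^*\nabla\Psi=0$ and $|\Psi|^2$ is subharmonic. Hence a solution with $\Psi\to0$ at infinity has $\Psi=0$ and is a monopole.

The spinor bundle of $Z$ is $S=S^+\oplus S^-$, with $S^+=T^*Z$ and $S^-=\R\oplus\Lambda^2_7$. Clifford multiplication on $S^+$ is $\gamma(\alpha)u=(-\langle\alpha,u\rangle,2\pi_7(\alpha\wedge u))$. Let $\gamma_9=\pm1$ on $S^\pm$. The Dirac operator $D$ on $S\otimes E$ is formally self-adjoint, and
\begin{equation}\label{eq:weitz}
D^2=\nabla^*\nabla+\gamma(\bF).
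\end{equation}
For a section $w$ of $S^+\otimes E$, the connection $\bA+w$ has $\pi_7\bF=0$ and satisfies $d_\bA^*w=0$ exactly when
\begin{equation}\label{eq:pde}
\fe+Dw+Q(w,w)=0,\qquad\text{where } \fe=2\pi_7\bF_\bA,\quad Q(w,w')=\pi_7[w\wedge w'].
\end{equation}

Let $\nu$ be the normal bundle of $N$. Along $N$ we have $T^*Z=T\oplus V$, where $T=T^*N\oplus\R ds$ and $V=\nu^*\oplus\R dt$ are Cayley planes. We recall some linear algebra (see \cite{W2}). There is an orthogonal splitting into bundles of rank $4$
\[
S^-=\Sigma\oplus T',\qquad \Sigma=\gamma(V)V=\gamma(T)T,\qquad T'=\gamma(T)V.
\]
We orient $V$ so that the kernel of $\pi_7$ on $\Lambda^2V$ is $\Lambda^-V$. This acts trivially on $T\oplus\Sigma$. For a connection on a fibre of $\nu$, the condition $\pi_7\bF=0$ is thus the Bogomolny equation. We decompose $2$-forms as $\Xi=\Xi^V+\Xi^{\mix}+\Xi^T$ according to $\Lambda^2V\oplus(T\otimes V)\oplus\Lambda^2T$.

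The exponential map identifies $\{z\in\nu:|z|<4r_0\}$ with a tube around $N$, and we put $r=|z|$. On the tube we identify $S$ with the pull-back of $S|_N$ by parallel transport along normal geodesics. This respects $\gamma$ and $\pi_7$. An adapted coframe along $N$ extends to the tube in two ways: as $e^i,e^a$ by parallel transport, and as $\theta^i,\theta^a$ by pull-back and the normal connection. Here $i$ is tangential and $a$ is normal. The Taylor expansion of Jacobi fields gives
\begin{equation}\label{eq:frame}
\theta^i=e^i+O(r),\qquad \theta^a=e^a+O(r^2).
\end{equation}

\section{Dirac monopoles and Fueter sections}\label{sec:data}

Let $L$ be a Hermitian line bundle on $X\setminus N$, identified near $N$ with a pull-back from the sphere bundle of $\nu$. A connection $B_0$ over the sphere bundle, pulled back to $\nu\setminus0$, is \emph{standard of charge $k$} if its curvature has no mixed component and $(B_0,-k/|y|)$ solves the Bogomolny equation on each fibre.

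Such connections exist when $L$ has degree $2k$ on the fibres, for the appropriate orientation. Indeed $L$ is then the product of a pull-back from $N$ and the $k$th power of the vertical tangent bundle, which has a natural connection. The existence of $L$ is a topological condition on $N$.

\begin{defn}
A \emph{Dirac monopole of charge $k$} is an abelian monopole $(B,f)$ on $L$ with $F_B=O(\rho^{-2})$ and $f=O(\rho^{-3})$ on the end, such that near $N$
\[
B+f\,dt=B_0+(f_0-k/r)\,dt+b,\qquad b=O(r^{3/4}),
\]
with $B_0$ standard and $f_0\in C^\infty(N)$. The estimates are to persist under repeated differentiation, along dilation invariant vector fields on the end and along smooth vector fields tangent to $N$ near $N$.
\end{defn}

On compact $G_2$-manifolds, Dirac monopoles were constructed in \cite{O3}.

\begin{prop}\label{prop:dirac}
Given $L$ and a standard connection $B_1$, there is a Dirac monopole for which $B_0-B_1$ is pulled back from $N$. If $B_1$ is $G$-invariant, so are $B$, $f$ and $B_0$.
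\end{prop}

\begin{proof}
Extend $B_1-(k/r)dt$ to an invariant connection $\bB_1$ over $X\setminus N$ which on the end is pulled back from the link. Put $e=2\pi_7\bF_{\bB_1}$. Then $e=O(\rho^{-2})$ on the end. By (\ref{eq:frame}), $e$ is bounded near $N$, and so are its derivatives along vector fields tangent to $N$.

For the untwisted Dirac operator we have $D^2=\nabla^*\nabla$. Using $\rho^{-1}$ as a barrier on the end, we solve $D^2u=-De$ weakly with $u=O(\rho^{-1})$. Then $Du+e$ is a decaying harmonic spinor, so it vanishes. Hence $\bB_1+u$ has $\pi_7\bF=0$, and its $dt$ and $ds$ components are harmonic on $X\setminus N$. The barrier $\rho^{-3}$ gives $f=O(\rho^{-3})$.

Let $\nabla_I$ be a product of derivatives along smooth vector fields tangent to $N$. Then $D\nabla_Iu$ equals $-\nabla_Ie$ plus first order operators applied to the $\nabla_Ju$ with $|J|<|I|$. By induction, $\nabla_Iu\in W^{1,q}_{loc}\subset C^{0,3/4}$ for all large $q$. It follows that $u|_N$ is smooth. It also follows that $u$ differs from any smooth extension of $u|_N$ by $O(r^{3/4})$, with derivatives.

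The $ds$ component of $u$ is bounded, harmonic and decaying, so it is zero. The $dt$ component of $u|_N$ is $f_0$, and the tangential component is absorbed into $B_0$. The normal component is removed by a gauge transformation whose phase is linear in $z$ near $N$. Every step can be made invariant.
\end{proof}

We now turn to the total space of $\nu$, whose points we denote by $y$. Let $E_1\to\nu$ be a rank $3$ bundle, identified over $|y|\geq R_0$ with $\R\tau\oplus L$, where $\tau$ is a unit section. Let $\cS^q$ be the space of smooth sections whose $\tau$-component is $O(|y|^{-q})$ and whose $L$-component decays faster than any power. These bounds are to persist under repeated differentiation along horizontal lifts and the fields $|y|\partial_a$. Note that brackets of such sections decay faster than any power.

\begin{defn}\label{def:fueter}
A \emph{Fueter section} asymptotic to $(B,f)$ is a connection $\bA_1=A_1+\Phi_1dt+\Psi_1ds$ on $E_1$ such that:
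\begin{enumerate}
\item the difference $\bA_1-\big(B_0+(1-k/|y|)dt\big)\tau$ has $V$-component in $\cS^2$ and $T$-component in $\cS^1$;
\item $\pi_7\bF_1^V=0$;
\item $\pi_7\bF_1^{\mix}=0$.
\end{enumerate}
\end{defn}

By (1) and (2), each fibre carries a monopole of mass $1$ and charge $k$. Let $M_k$ be the moduli space of framed monopoles, a manifold of dimension $4k$ \cite{T,AH}. Let $D_1^V$ be the Dirac operator along the fibres, including the $t$ direction. Let $\cH_x$ be the completion of $C_c^\infty(\nu_x,S\otimes E_1)$ in the norm $\|\nabla^Vu\|_{L^2}$.

\begin{lemma}\label{lem:fibre}
Assume (1) and (2).
\begin{enumerate}
\item[(a)] $D_1^V:\cH_x\to L^2$ is Fredholm. Its kernel $\cK_x$ lies in $L^2$, and its image is $\cK_x^\perp$.
\item[(b)] $\cK_x=\cK^+_x\oplus\cK_x^-$, with values in $V$ and $T'$ respectively. The space $\cK_x^+$ is the tangent space of $M_k$, and $\gamma(\alpha)$ exchanges $\cK_x^\pm$ for $0\neq\alpha\in T$.
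\item[(c)] The $\cK_x$ form a smooth bundle whose smooth sections lie in $\cS^2$. On a fibre, if $u\in\cH_x$ and $D_1^Vu\in\cS^2$, then $u\in\cS^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $|y|$ the curvature is $O(|y|^{-2})$, and $[\Phi_1,u]$ controls the component of $u$ orthogonal to $\Phi_1$. So the Weitzenb\"ock formula and Hardy's inequality give $\|\nabla^Vu\|\leq C\|D_1^Vu\|+C\|u\|_{L^2(|y|\leq R)}$ for some $R$. The kernel is therefore finite dimensional and the image is closed. The cokernel is the $L^2$ kernel, which lies in $\cH_x$ by the same estimate.

Outside a ball, $D_1^V$ is the sum of a rapidly decaying term and two operators. One is the Euclidean Dirac operator on the $\tau$-component. The other acts on the $L$-component and has square $\nabla_{A_1}^*\nabla_{A_1}+1+O(|y|^{-1})$. If $u\in\cH_x$ and $D_1^Vu\in\cS^2$, the maximum principle shows that the $L$-component decays rapidly. Convolution with the Euclidean Green's kernel, which has size $|y|^{-2}$, then gives $u\in\cS^1$. It gives $u\in\cS^2$ if $D_1^Vu$ decays rapidly. In particular $\cK_x\subset L^2$, which proves (a).

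On $(T\oplus\Sigma)\otimes E_1$ the square of $D_1^V$ is $\nabla^{V*}\nabla^V$, so there is no kernel there. On $V\otimes E_1$, the operator is the linearised Bogomolny equation with Coulomb gauge fixing, whose $L^2$ kernel is $TM_k$. Since $\gamma(\alpha)$ anticommutes with $D_1^V$, we obtain (b).

The kernels have constant dimension, so they form a smooth bundle. Differentiating $D_1^V\kappa=0$ with respect to $x$ produces right-hand sides that are brackets of elements of $\cS^2$. These decay rapidly, and (c) follows by induction.
\end{proof}

Let $\Pi$ be the fibrewise $L^2$ projection onto $\cK$. Adding a section $u$ of $T\otimes E_1$ to $\bA_1$ changes $2\pi_7\bF_1^{\mix}$ by $D_1^Vu$. So condition (3) determines the horizontal components of $\bA_1$, and it can be solved for them exactly when $\Pi\,\pi_7\bF_1^{\mix}=0$. This is the Fueter equation for the section of the bundle of moduli spaces $M_k$, twisted by $B_0$ (compare \cite{DS,H}).

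Let $D^T$ be the Dirac operator along the horizontal lifts of $T$. It is formed with $\bA_1$ and with the spin connection on $S|_N$ that preserves $T\oplus V$. The linearised Fueter operator is
\[
\fF=\Pi D^T:\Gamma(\cK^\pm)\to\Gamma(\cK^\mp).
\]
It is a formally self-adjoint Dirac operator on $N$.

If $n=6$, then $\fF$ cannot be onto $\Gamma(\cK^-)$. It has index zero, and its kernel contains the section $d^V\Phi_1$ that rotates the framing. We put $\kappa_0=\gamma(ds)d^V\Phi_1\in\Gamma(\cK^-)$ if $n=6$, and $\kappa_0=0$ if $n=7$.

\begin{defn}
The Fueter section is \emph{unobstructed} if $\fF\,\Gamma(\cK^+)+\R\kappa_0=\Gamma(\cK^-)$. It is \emph{unobstructed for $G$-invariant sections} if this holds for the subspaces of invariant sections.
\end{defn}

\section{The approximate solution}\label{sec:approx}

Put $\eps=1/m$ and $\mu=m+f_0$. We map the tube into $\nu$ by $y=\mu z$, and glue $E_1$ to $\R\tau\oplus L$ to obtain a bundle $E\to X$. Let $\varrho>0$ equal $(\eps^2+r^2)^{1/2}$ on the tube and $\rho$ on the end, and be comparable to $1$ in between.

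From now on, horizontal lifts are taken in the $y$ coordinates, and $\theta^a$ is $\mu^{-1}$ times the pull-back of the vertical coframe of $\nu$. This changes $\theta^a$ by $z^ad\log\mu=O(\eps r)$. So (\ref{eq:frame}) holds with $\varrho$ in place of $r$.

Fix a finite set $\cV$ of vector fields spanning $TX$ as follows. On $r\leq2r_0$ take the horizontal lifts of a spanning set of vector fields on $N$, and $\varrho$ times a spanning set of sections of $\nu$. Cut these off in $2r_0<r<3r_0$. Add fixed vector fields that vanish on $r\leq 2r_0$ and are dilation invariant on the end. We write $\nabla_I$ for a product of derivatives along $\cV$, and $w=\cO(g)$ if $|\nabla_Iw|\leq C_Ig$ for all $I$. All constants, including those in $\lesssim$, are independent of small $\eps$.

Set
\[
\bA^{\inn}=A_1+\mu\Phi_1dt+\Psi_1ds,\qquad \bB^{\inn}=B_0+(\mu-k/r)dt,\qquad \bB=B+(m+f)dt,
\]
so that $\bB=\bB^{\inn}+b$ on the tube. For $r\geq2R_0\eps$, the form $\ba=\bA^{\inn}-\bB^{\inn}\tau$ is $\cO(\eps\varrho^{-2})$, and its $L$-component is $\cO(\eps^{q-1}\varrho^{-q})$ for every $q$.

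Let $\zeta(r)$ be a cut-off equal to $1$ for $r\leq r_0$ and to $0$ for $r\geq2r_0$. Let $\zeta_\eps$ be a fixed function of $r/\eps$ equal to $0$ for $r\leq2R_0\eps$ and to $1$ for $r\geq3R_0\eps$. The approximate solution is
\[
\bA=\bA^{\inn}+\zeta_\eps b\tau\quad\text{for }r\leq r_0,\qquad \bA=\bB\tau+\zeta\ba\quad\text{for }r\geq3R_0\eps .
\]
The two formulae agree where both apply.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item[(a)] $\fe$ is supported in $r\leq2r_0$, and $\fe=\cO(\eps\varrho^{-5/4})$.
\item[(b)] $\bF=\cO(\varrho^{-2})$, and $\iota_\xi\bF=\cO(\varrho^{-1})$ for $\xi\in\cV$.
\item[(c)] On $r\leq2r_0$ we have $D=D^V+D^T+R$, where $D^V=\mu D_1^V$ and
\[
R=\textstyle\sum_{\xi\in\cV}\cO(\varrho)\nabla_\xi+\cO(\varrho^{3/4}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the coframe $\theta$, the curvature of $\bA^{\inn}$ is
\begin{equation}\label{eq:curv}
\mu^2\bF_1^V+\mu\bF_1^{\mix}+\bF_1^T+\Phi_1\,d\mu\wedge dt .
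\end{equation}
The same formula holds for $\bB^{\inn}$, starting from $B_0+(1-k/|y|)dt$. Suppose that the components of a form $\Xi$ in this coframe satisfy $\pi_7\Xi^V=\pi_7\Xi^{\mix}=0$. Then (\ref{eq:frame}) shows that its true projection on $X$ is
\[
\pi_7\Xi=\cO(\varrho^2)\Xi^V+\cO(\varrho)\Xi^{\mix}+\cO(1)\Xi^T.
\]
For $r\leq3R_0\eps$ this gives $\pi_7\bF_{\bA^{\inn}}=\cO(1)$, and the term $\zeta_\eps b\tau$ contributes $\cO(\eps^{-1/4})$. For $3R_0\eps\leq r\leq r_0$ we use $\pi_7\bF_\bB=0$ and
\[
\bF_\bA-\bF_\bB\tau=\big(\bF_{\bA^{\inn}}-\bF_{\bB^{\inn}}\tau\big)+[\ba\wedge b\tau].
\]
In the first term on the right, the four parts corresponding to (\ref{eq:curv}) are $\cO(\eps\varrho^{-3})$, $\cO(\eps\varrho^{-2})$, $\cO(\eps\varrho^{-1})$ and $\cO(\eps^2\varrho^{-2})$. Its projection is therefore $\cO(\eps\varrho^{-1})$. The second term is $\cO(\eps\varrho^{-2}\varrho^{3/4})$. For $r\geq r_0$, only $\zeta\ba$ contributes, and it gives $\cO(\eps)$. This proves (a).

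Part (b) follows from (\ref{eq:curv}), from $\bF_1^{\mix}\in\cS^2$, and from the bounds on $b$, $F_B$ and $f$.

For (c), the frame error (\ref{eq:frame}) contributes $\cO(\varrho)\nabla_\xi$, and $\bA-\bA^{\inn}=\cO(\varrho^{3/4})$. The spin connection differs from the pull-back of its restriction to $N$ by $\cO(\varrho)$. That restriction differs from the connection used in $D^T$ by the second fundamental form. The resulting term in $D$ is a multiple of Clifford multiplication by the mean curvature, which vanishes because $N$ is calibrated.
\end{proof}

We use the norms
\[
\|e\|_l=\sum_{|I|\leq l}\|\nabla_Ie\|_{L^2},\qquad \|u\|_{\cH_l}=\|\nabla u\|_l+\|u/\varrho\|_l .
\]
Let $L_l$ and $\cH_l$ be the corresponding completions of $C_c^\infty$, and put $\cH=\cH_0$. Recall that $\nabla u$ includes $[\Phi,u]$. The Hardy inequalities on the normal fibres and on the end, with Kato's inequality, give $\|u/\varrho\|\lesssim\|\nabla u\|$. By Lemma \ref{lem:approx}(b),
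\begin{equation}\label{eq:comm}
[\nabla_\xi,\nabla]=\cO(1)\nabla+\cO(\varrho^{-1})\qquad(\xi\in\cV).
\end{equation}

The fields in $\cV$ define a metric of uniformly bounded geometry. Its unit balls have $g$-volume comparable to $\varrho^3$ near $N$ and to $\varrho^n$ on the end. So Sobolev embedding gives
\begin{equation}\label{eq:sob}
|e|\lesssim\varrho^{-3/2}\|e\|_4\ \text{ on }X,\qquad |e|\lesssim\rho^{-n/2}\|e\|_4\ \text{ on the end}.
\end{equation}

Put $a(u)=|u|/\varrho+|[\Phi,u]|$. Where $\varrho/\eps$ is large we have $|\Phi|\geq1/(2\eps)$, so the part of $u$ orthogonal to $\Phi$ is at most $2\eps a(u)$. Elsewhere $|u|\lesssim\eps a(u)$. Hence, everywhere,
\begin{equation}\label{eq:bracket}
|[u,u']|\lesssim\eps\varrho\,a(u)\,a(u').
\end{equation}

From now on we fix $l=8$.

\begin{lemma}\label{lem:quad}
$\|[w,w']\|_l\lesssim\eps^{1/2}\|w\|_{\cH_l}\|w'\|_{\cH_l}$.
\end{lemma}

\begin{proof}
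By (\ref{eq:comm}), $a(\nabla_Iw)$ is bounded in $L^2$ by $\|w\|_{\cH_l}$ for $|I|\leq8$. By (\ref{eq:sob}), it is bounded pointwise by $\varrho^{-3/2}\|w\|_{\cH_l}$ for $|I|\leq4$. Apply the Leibniz rule, (\ref{eq:bracket}) and $\eps\varrho^{-1/2}\lesssim\eps^{1/2}$.
\end{proof}

\section{The linearised equation}\label{sec:linear}

On $\nu$ we use the measure $\eps^3dy\,\mathrm{vol}_N$, which is uniformly equivalent to the Riemannian measure on the tube. Fix a radial cut-off $\chi(y)$ of compact support such that $\Pi\chi\Pi$ is invertible on $\cK$. For $v\in\Gamma(\cK)$ and sections $e,u$ over $X$, define
\[
jv=\eps^{-3/2}\zeta v,\qquad j^*e=\eps^{3/2}\Pi(\zeta e),\qquad pu=\eps^{3/2}(\Pi\chi\Pi)^{-1}\Pi(\chi u).
\]
These commute with $\gamma(T)$ and $\gamma_9$.

By Lemma \ref{lem:fibre}, a fixed section $\kappa$ of $\cK$ has $j\kappa=\cO(\eps^{1/2}\varrho^{-2})$ and $\nabla j\kappa=\cO(\eps^{1/2}\varrho^{-3})$. Integrating over the fibres, we find that $j^*j=1+\cO(\eps)$. Writing $H^q$ for Sobolev norms on $N$, we also find, for $q\leq l$,
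\begin{equation}\label{eq:j}
\begin{gathered}
\|jv\|_q\lesssim\|v\|_{H^q},\qquad \|jv\|_{\cH_q}\lesssim\eps^{-1}\|v\|_{H^q}+\|v\|_{H^{q+1}},\\
\|j^*e\|_{H^q}\lesssim\|e\|_q,\qquad \|j^*e\|_{H^q}\lesssim\eps^{1/2}\|e/\varrho\|_q,\qquad \|pu\|_{H^q}\lesssim\eps\|u\|_{\cH_q}.
\end{gathered}
\end{equation}

We first invert $D$ on the whole of $S\otimes E$, after giving the zero modes a mass.

\begin{prop}\label{prop:mass}
For small $\eps$, the operator $\mathbb{L}=D+\eps^{-1}j\gamma_9p:\cH_l\to L_l$ is an isomorphism, and its inverse is bounded uniformly in $\eps$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to the core.} By (\ref{eq:bracket}), $|\langle\gamma(\bF)u,u\rangle|\lesssim(\eps/\varrho)a(u)^2$. Where $\varrho\geq R_1\eps$, for a large fixed $R_1$, this term can be absorbed in (\ref{eq:weitz}). Thus
\begin{equation}\label{eq:core}
\|u\|_\cH\lesssim\|Du\|+\eps^{-1}\|u\|_{L^2(\varrho\leq R_1\eps)}.
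\end{equation}

\emph{Step 2: the estimate $\|u\|_\cH\lesssim\|\mathbb{L}u\|$.} Let $u\in C_c^\infty$, and put $v=pu$ and $\eta=\eps^{-1}\gamma_9v$. Then $\|\eta\|\lesssim\|u\|_\cH$. Choose $\beta(r)$ equal to $1$ for $r\leq\eps^{3/4}$ and to $0$ for $r\geq\eps^{1/2}$, with $|d\beta|\lesssim(\varrho|\log\eps|)^{-1}$. Regard $u'=\beta u$ as a section over $\nu$. Then $pu'=v$, and
\[
(D^V+D^T)u'+\eps^{-3/2}\eta=\beta\mathbb{L}u+\gamma(d\beta)u-Ru'+(1-\beta)\eps^{-3/2}\eta .
\]
The last three terms are $o(1)\|u\|_\cH$ in $L^2$ as $\eps\to0$. This follows from the choice of $\beta$, Lemma \ref{lem:approx}(c) and the decay of $\cK$, respectively. Write $\delta$ for any quantity bounded by $C\|\mathbb{L}u\|+o(1)\|u\|_\cH$.

The term $D^Vu'$ is orthogonal to $\eta$. Moreover
\[
D^VD^T+D^TD^V=\mu\gamma(\bF_1^{\mix})+\gamma(d\mu)D_1^V=\cO(\eps\varrho^{-2})+\cO(\eps)D^V .
\]
Both $D^V$ and $D^T$ are formally self-adjoint on $\nu$, so $|\langle D^Vu',D^Tu'\rangle|\lesssim\eps\|u\|_\cH^2$. Therefore
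\[
\|D^Vu'\|+\|D^Tu'+\eps^{-3/2}\eta\|\leq\delta .
\]

Now apply $p$ to the second term. We have $p(\eps^{-3/2}\eta)=\eta$. The difference $pD^T-\fF p$ involves no derivatives of $u'$ and sees only the support of $\chi$, so it contributes $O(\eps)\|u\|_\cH$. Hence $\|\fF v+\eps^{-1}\gamma_9v\|\leq\delta$. Since $\fF$ is symmetric and anticommutes with $\gamma_9$, the two summands are orthogonal. This gives $\|\eta\|=\eps^{-1}\|v\|\leq\delta$.

On each fibre, $D_1^V$ is Fredholm and $p$ is injective on its kernel. Rescaling and integrating over $N$ gives
\[
\eps^{-1}\|u\|_{L^2(\varrho\leq R_1\eps)}\lesssim\|D^Vu'\|+\eps^{-1}\|v\|\leq\delta .
\]
Also $\|Du\|\leq\|\mathbb{L}u\|+\|j\eta\|\leq\delta$. The estimate now follows from (\ref{eq:core}).

\emph{Step 3: surjectivity.} Fix $\eps$. By (\ref{eq:core}), $D:\cH\to L^2$ has finite dimensional kernel and closed image. Its cokernel is the $L^2$ kernel of $D$. Let $\chi_R$ be a cut-off of the form $\chi_1(\rho/R)$, equal to $1$ on the interior. Applying (\ref{eq:core}) to these cut-offs of an element of the $L^2$ kernel shows that it lies in $\cH$. So $D$ is Fredholm of non-negative index.

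The operator $K=\mathbb{L}-D$ is compact, by Rellich's theorem. Thus $\mathbb{L}:\cH\to L^2$ is injective and has non-negative index, so it is an isomorphism.

\emph{Step 4: derivatives.} The operator $K$ is a fibrewise integral operator. Its kernel is $\cO(\eps^{-2}\varrho^{-2})$, and is supported where $r\lesssim\eps$ in the variable of integration. For $\xi\in\cV$, the commutator $[\nabla_\xi,K]$ has the same form. To see this, differentiate under the integral if $\xi$ is horizontal, and integrate by parts if it is vertical.

Together with (\ref{eq:comm}), this gives $\|[\nabla_\xi,\mathbb{L}]u\|_q\lesssim\|u\|_{\cH_q}$. By induction on $q$, we get $\|u\|_{\cH_q}\lesssim\|\mathbb{L}u\|_q$ for compactly supported $u$ and $q\leq l$.

Finally, let $u\in\cH$ with $\mathbb{L}u\in L_l$. Elliptic regularity gives $u\in H^{l+1}_{loc}$. For $q\geq1$ we have $\|\gamma(d\chi_R)u\|_q\lesssim\|u\|_{\cH_{q-1}}$. Applying the estimate to $\chi_Ru$ therefore shows inductively that $u\in\cH_l$.
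\end{proof}

We now remove the mass term, using the Fueter operator. From here on all sections are $G$-invariant, which is possible because all our operators commute with $G$.

For a section $e$ of $S^-\otimes E$, put
\[
\|e\|_*=\|e\|_l+\eps^{-1/2}\|j^*e\|_{H^{l-1}} .
\]
For $U=(u,v,\lambda)$, with $u$ a section of $S^+\otimes E$, $v$ a section of $\cK^+$ and $\lambda\in\R$, put
\[
\|U\|=\|u\|_{\cH_l}+\eps^{-1/2}\|v\|_{H^l}+\|v\|_{H^{l+1}}+|\lambda|,\qquad w_U=u+jv .
\]

\begin{prop}\label{prop:inverse}
For small $\eps$, the map $U\mapsto Dw_U-\lambda j\kappa_0$ has a right inverse $P$ with $\|Pe\|\lesssim\|e\|_*$.
\end{prop}

\begin{proof}
Solve $\mathbb{L}(u+u^-)=e$, with $u$ and $u^-$ of positive and negative chirality. Put $\eta=-\eps^{-1}pu^-$. The $S^-$ component of the equation gives
\[
Du+j\eta=e,\qquad \|u\|_{\cH_l}+\|\eta\|_{H^l}\lesssim\|e\|_l .
\]

One derivative lower, $\eta$ satisfies a better estimate. Since $\Pi D_1^V=0$, we have $j^*D^Vu=-\eps^{3/2}\Pi(\gamma(d^V\zeta)u)$. The operator $D^T+R$ is of first order in the $\nabla_\xi$, with $\cO(1)$ coefficients. As in (\ref{eq:j}), it follows that $\|j^*Du\|_{H^{l-1}}\lesssim\eps^{1/2}\|u/\varrho\|_l$. Applying $j^*$ to the equation therefore gives
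\[
\|\eta\|_{H^{l-1}}\lesssim\eps^{1/2}\|e\|_* .
\]

Since $\fF$ is elliptic and the Fueter section is unobstructed, we can write $\eta=\fF v-\lambda\kappa_0$. Here $(v,\lambda)$ depends linearly on $\eta$, and $\|v\|_{H^{q+1}}+|\lambda|\lesssim\|\eta\|_{H^q}$ for $q=l-1,l$. So $U=(u,v,\lambda)$ has $\|U\|\lesssim\|e\|_*$. Since $D^Vv=0$,
\[
Dw_U-\lambda j\kappa_0-e=\eps^{-3/2}\zeta(1-\Pi)D^Tv+\eps^{-3/2}[D^V+D^T,\zeta]v+R\,jv .
\]

Call the terms on the right $e_1,e_2,e_3$. Since $\gamma(T)$ preserves $\cK$, the operator $(1-\Pi)D^T$ is of order zero in $v$, with coefficients in $\cS^2$. Also $j^*e_1=\Pi\big((\zeta^2-1)(1-\Pi)D^Tv\big)$. The term $e_2$ is supported in $r\geq r_0$. Hence
\[
\|e_1+e_2\|_l\lesssim\|v\|_{H^l},\qquad \|j^*(e_1+e_2)\|_{H^{l-1}}\lesssim\eps\|v\|_{H^l}.
\]
The term $e_3$ is linear in $v$ and its first derivatives, with coefficients $\cO(\eps^{1/2}\varrho^{-5/4})$. We have
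\begin{equation}\label{eq:integrals}
\int_0^{2r_0}\varrho^{-5/2}r^2dr\lesssim1,\qquad \int_0^{2r_0}\varrho^{-13/4}r^2dr\lesssim\eps^{-1/4}.
\end{equation}
So $\|e_3\|_l\lesssim\eps^{1/2}\|v\|_{H^{l+1}}$ and $\|j^*e_3\|_{H^{l-1}}\lesssim\eps^{3/4}\|v\|_{H^l}$.

Altogether $\|e_1+e_2+e_3\|_*\lesssim\eps^{1/2}\|e\|_*$. A Neumann series now gives $P$.
\end{proof}

\section{Monopoles of large mass}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. By Lemma \ref{lem:approx}(a) and (\ref{eq:integrals}), we have $\|\fe\|_l\lesssim\eps$ and $\|j^*\fe\|_{H^{l-1}}\lesssim\eps^{5/4}$. Hence
\begin{equation}\label{eq:error}
\|\fe\|_*\lesssim\eps^{3/4}.
\end{equation}

\begin{lemma}\label{lem:Q}
$\|Q(w_U,w_{U'})\|_*\lesssim\eps^{-1/2}\|U\|\,\|U'\|$.
\end{lemma}

\begin{proof}
By (\ref{eq:j}), $\|jv\|_{\cH_l}\lesssim\eps^{-1/2}\|U\|$. So Lemma \ref{lem:quad} gives the bound for $\|\cdot\|_l$.

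The sections $jv$ and $jv'$ take values in $V$, so $Q(jv,jv')$ takes values in $\Sigma$. Since $\cK^-$ takes values in $T'$, we get $j^*Q(jv,jv')=0$. Each remaining term contains $u$ or $u'$, and so has $\|\cdot\|_l$ norm $\lesssim\|U\|\|U'\|$. The bound for the $j^*$ part follows from (\ref{eq:j}).
\end{proof}

By (\ref{eq:error}), Proposition \ref{prop:inverse} and Lemma \ref{lem:Q}, the map $e\mapsto-\fe-Q(w_{Pe},w_{Pe})$ preserves a ball of radius $C\eps^{3/4}$ in the norm $\|\cdot\|_*$. Its Lipschitz constant there is $O(\eps^{1/4})$. The fixed point gives $w$ and $\lambda$ with
\begin{equation}\label{eq:solution}
\fe+Dw+Q(w,w)=\lambda j\kappa_0,\qquad \|w\|_{\cH_l}\lesssim\eps^{1/4}.
\end{equation}
By elliptic regularity $w$ is smooth. By (\ref{eq:sob}), $|\nabla_Iw|\lesssim\eps^{1/4}\varrho^{-1/2}$ for $|I|\leq4$, and $|w|/\rho+|\nabla w|\lesssim\rho^{-n/2}$ on the end.

From now on, write $\bA+w=A+\Phi dt+\Psi ds$. The pointwise bounds show that $|\Phi|\to m$, $\Psi\to0$ and $F_A=O(\rho^{-2})$ at infinity. They also give statements (2) and (3) of the theorem. Irreducibility follows from (2).

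Lemma \ref{lem:quad}, (\ref{eq:curv}) and the bounds on $b$ and $f$ give
\begin{equation}\label{eq:energy}
\|d_A\Phi-\zeta\mu^2d^V\Phi_1\|_{L^2}+\|d_A\Psi\|_{L^2}\lesssim1 ,
\end{equation}
where $d^V\Phi_1$ is computed in the $y$ coordinates and regarded as a section of $V\otimes E$. Each fibre has $\int|d^V\Phi_1|^2dy=4\pi k$, so this proves statement (1). If $n=7$, then $\kappa_0=0$ and the proof is complete. If $n=6$, it is completed by the following lemma and the remark after (\ref{eq:complex}).

\begin{lemma}
If $n=6$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Put $\alpha=d_A\Phi+Jd_A\Psi$ and $\mathcal{E}=*(F_A\wedge\Theta)-\alpha$. By the definition of $\kappa_0$, equation (\ref{eq:solution}) says that $\mathcal{E}=c\lambda\eps^{-3/2}\zeta Jd^V\Phi_1$, for a constant $c\neq0$. By (\ref{eq:energy}), $\int\langle\mathcal{E},J\alpha\rangle$ is $\lambda$ times a non-zero number of size $\eps^{-1/2}$. We show that this integral vanishes.

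Let $\Theta'=\mathrm{Im}\,\Omega$. Since $\langle\alpha,J\alpha\rangle=0$, the Bianchi identity gives
\[
\langle\mathcal{E},J\alpha\rangle\,\mathrm{vol}=d\big(\pm\langle\Phi,F_A\rangle\wedge\Theta'\pm\langle\Psi,F_A\rangle\wedge\Theta\big).
\]
Multiply by $\chi_R$, integrate by parts, and let $R\to\infty$. On the end we have $|F_B\wedge\Theta|=|df|$, so $F_A\wedge\Theta$ and $F_A\wedge\Theta'$ lie in $L^2$ there. So do $(\Phi-m\tau)/\rho$ and $\Psi/\rho$. Hence the only term that can survive is
\[
m\int d\chi_R\wedge\langle\tau,F_A\rangle\wedge\Theta' .
\]
Now $\langle\tau,F_A\rangle$ is the sum of $F_B$, an exact form, and a term quadratic in the $L$-component of $w$. That component is in $L^2$, so the last two contribute nothing in the limit. By Stokes' theorem on $X\setminus N$, the form $F_B$ contributes $\pm4\pi km\int_N\Theta'$. This is zero because $N$ is special Lagrangian.
\end{proof}

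\section{Monopoles on the cotangent bundle of $S^3$}\label{sec:stenzel}

In this section we prove Theorem \ref{thm:stenzel}. The Stenzel structure on $X=T^*S^3$ is asymptotically conical and invariant under $SU(2)\times SU(2)$ \cite{S,O2}. The zero section $N=SU(2)$ is special Lagrangian. The exponential map and left translation identify $X$ with $\nu=SU(2)\times\R^3$, on which the action is $(g,h)(x,y)=(gxh^{-1},\mathrm{Ad}_hy)$. Every $SO(3)$-bundle on $X$ is trivial, and so lifts to $SU(2)$.

Let $(A,\Phi)$ be a monopole on $\R^3$ of mass $1$ and charge $k$. Suppose that its class in $M_k/U(1)$ is an isolated fixed point of a closed subgroup $\Gamma\subset SO(3)$. This has two consequences. First, $\Gamma$ fixes no non-zero vector, since translation along it would produce nearby fixed points. Second, $\Gamma$ fixes no non-zero tangent vector of $M_k/U(1)$ at this point, so the $\Gamma$-invariant part of $\cK^+$ is $\R\,d_A\Phi$.

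The monopole is irreducible, so $\Gamma$ lifts uniquely to its $SO(3)$-bundle. Let $E_1$ be the pull-back of this bundle to $\nu$. Let $G=SU(2)\times\widetilde\Gamma$, where $\widetilde\Gamma\subset SU(2)$ is the preimage of $\Gamma$.

\begin{prop}\label{prop:hom}
There is a $G$-invariant Dirac monopole of charge $k$ along $N$, and a $G$-invariant Fueter section asymptotic to it which equals $(A,\Phi)$ on each fibre. It is unobstructed for $G$-invariant sections.
\end{prop}

\begin{proof}
By \cite[Ch.~IV]{JT}, we have $|\Phi|=1-k/|y|+O(|y|^{-2})$, and the components of $F_A$ and $d_A\Phi$ orthogonal to $\tau=\Phi/|\Phi|$ decay exponentially, with all derivatives. Radial parallel transport for the projected connection identifies $\tau^\perp$ with the pull-back of a line bundle $L\to S^2$. In this gauge, $(A,\Phi)$ differs from the Euclidean Dirac monopole by an element of $\cS^2$.

The limiting connection $B^\flat$ on $L$ has constant curvature. It therefore identifies $L$ with the $k$th power of $TS^2$, with $\Gamma$ acting in the natural way up to a character. Pull $L$ back to $X\setminus N$, and let $B_1$ be its natural standard connection. Proposition \ref{prop:dirac} gives an invariant Dirac monopole. The difference $B_0-B_1$ is a left-invariant $1$-form on $N$ fixed by $\Gamma$, so $B_0=B_1$.

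Let $e_i$ be a left-invariant orthonormal frame of $N$. By equivariance, the horizontal lift of $e_i$ is $e_i+Y_i$, where $Y_i$ is an infinitesimal rotation of $\R^3$ about the axis $Je_i$. Also $B_1-B^\flat=\sum\beta_ie^i$, with $\beta_i$ homogeneous of degree zero in $y$. Let $\sigma_i$ be $\beta_i\tau$ multiplied by a radial cut-off that equals $1$ near infinity, and put
\[
\bA'=A+\Phi\,dt+\textstyle\sum\sigma_ie^i .
\]
This is invariant and satisfies (1) and (2) of Definition \ref{def:fueter}. Write $\bF$ for the curvature of $A+\Phi\,dt$ on $\R^3\times\R$. The mixed curvature of $\bA'$ lies in $\cS^2$, and twice its projection by $\pi_7$ is
\[
e'=\textstyle\sum\gamma(e^i)\big(\iota_{Y_i}\bF-d^V\sigma_i\big).
\]

Since $\cK^-=\gamma(ds)\cK^+$, the invariant sections of $\cK^-$ are the multiples of $\kappa_0$. In particular $\Pi e'$ is such a multiple. We claim that it is zero.

The operator $\gamma(e^i)\gamma(ds)$ acts on $V$ as a self-dual complex structure. By $SO(3)$-equivariance, it takes the $t$ direction to $\pm Je_i$. Since $\bF$ is anti-self-dual, this operator takes $\iota_{\partial_t}\bF$ to $\pm\iota_{Je_i}\bF$. Hence, on each fibre,
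\[
\langle e',\kappa_0\rangle=\pm\sum_i\lim_{R\to\infty}\int_{|y|\leq R}\big\langle\iota_{Y_i}\bF-d^V\sigma_i,\ \iota_{Je_i}\bF\big\rangle .
\]
By anti-self-duality, $\langle\iota_{Y_i}\bF,\iota_{Je_i}\bF\rangle$ is a multiple of $\langle Y_i,Je_i\rangle|\bF|^2$, which vanishes pointwise. The form $\iota_{Je_i}\bF$ is coclosed, so the other term is the integral of $\langle\sigma_i,F_A(Je_i,\partial_r)\rangle$ over the sphere $|y|=R$. The curvature $2$-form of the Dirac monopole has no radial component. So this integrand is $O(R^{-3})$, and the claim follows.

By Lemma \ref{lem:fibre}, there is a unique section $u\in\cS^1$ of $T\otimes E_1$ with $D_1^Vu=-e'$. It is invariant by uniqueness, and $\bA_1=\bA'+u$ is a Fueter section. It is unobstructed for invariant sections, because $\kappa_0$ spans the invariant sections of $\cK^-$.
\end{proof}

Theorem \ref{thm:main} now gives the last statement of Theorem \ref{thm:stenzel}. It remains to find an isolated fixed point for each $k$.

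By Donaldson's theorem \cite{D,AH}, a splitting $\R^3=\mathbb{C}\times\R$ identifies $M_k$ with the space of rational functions of degree $k$ on $\mathbb{C}$ that vanish at infinity. The group $U(1)$ multiplies them by a phase, and translation along the axis multiplies them by a positive number. Rotation about the axis rotates the variable $z\in\mathbb{C}$, up to a phase factor.

The points of $M_k/U(1)$ fixed by $SO(2)$ are therefore the classes of $c/z^k$, and they form a single line of translates. A half-turn about a perpendicular axis acts on this line as a reflection. So the subgroup $O(2)\subset SO(3)$ has exactly one fixed point. This completes the proof of Theorem \ref{thm:stenzel}.

\begin{thebibliography}{HMM}

\bibitem[AH]{AH} M. Atiyah and N. Hitchin, {\em The geometry and dynamics of magnetic monopoles}, Princeton Univ. Press, 1988.

\bibitem[Ba]{Ba} M. Badran, {\em Nonabelian Higgs fields from minimal submanifolds}, arXiv:2610.35837.

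\bibitem[Br]{Br} S. Brendle, {\em Complex anti-self-dual instantons and Cayley submanifolds}, arXiv:math/0302094.

\bibitem[BS]{BS} R.L. Bryant and S.M. Salamon, {\em On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. {\bf 58} (1989), 829--850.

\bibitem[C]{C} A. Clarke, {\em Instantons on the exceptional holonomy manifolds of Bryant and Salamon}, arXiv:1308.6358.

\bibitem[D]{D} S.K. Donaldson, {\em Nahm's equations and the classification of monopoles}, Comm. Math. Phys. {\bf 96} (1984), 387--407.

\bibitem[DS]{DS} S.K. Donaldson and E. Segal, {\em Gauge theory in higher dimensions, II}, Surveys in Differential Geometry {\bf 16} (2011), 1--41.

\bibitem[EL]{EL} S.H. Esfahani and Y. Li, {\em Fueter sections and $\mathbb{Z}_2$-harmonic $1$-forms}, arXiv:2410.06367.

\bibitem[FNO]{FNO} D. Fadel, \'A. Nagy and G. Oliveira, {\em The asymptotic geometry of $G_2$-monopoles}, Mem. Amer. Math. Soc. {\bf 303} (2024).

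\bibitem[FO]{FO} D. Fadel and G. Oliveira, {\em Large mass limits of $G_2$ and Calabi--Yau monopoles: calibrated concentration, Higgs zeros, and abelianization}, arXiv:2608.05128.

\bibitem[H]{H} A. Haydys, {\em Gauge theory, calibrated geometry and harmonic spinors}, J. London Math. Soc. {\bf 86} (2012), 482--498.

\bibitem[HMM]{HMM} N.J. Hitchin, N.S. Manton and M.K. Murray, {\em Symmetric monopoles}, Nonlinearity {\bf 8} (1995), 661--692.

\bibitem[JT]{JT} A. Jaffe and C. Taubes, {\em Vortices and monopoles}, Birkh\"auser, 1980.

\bibitem[Li]{Li} Y. Li, {\em The large mass limit of $G_2$ and Calabi--Yau monopoles}, arXiv:2503.12075.

\bibitem[LM]{LM} {\em Large mass $G_2$ and Calabi--Yau monopoles near a smooth calibrated submanifold}, preprint, arXiv:2612.13910.

\bibitem[LO]{LO} J.D. Lotay and G. Oliveira, {\em $SU(2)^2$-invariant $G_2$-instantons}, Math. Ann. {\bf 371} (2018), 961--1011.

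\bibitem[O1]{O1} G. Oliveira, {\em Monopoles on the Bryant--Salamon $G_2$-manifolds}, J. Geom. Phys. {\bf 86} (2014), 599--632.

\bibitem[O2]{O2} G. Oliveira, {\em Calabi--Yau monopoles for the Stenzel metric}, Comm. Math. Phys. {\bf 341} (2016), 699--728.

\bibitem[O3]{O3} G. Oliveira, {\em $G_2$-monopoles with singularities (examples)}, arXiv:1609.05731.

\bibitem[PPS]{PPS} D. Parise, A. Pigati and D. Stern, {\em Nonabelian Yang--Mills--Higgs and Plateau's problem in codimension three}, arXiv:2502.07756.

\bibitem[S]{S} M.B. Stenzel, {\em Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. {\bf 80} (1993), 151--163.

\bibitem[T]{T} C.H. Taubes, {\em Stability in Yang--Mills theories}, Comm. Math. Phys. {\bf 91} (1983), 235--263.

\bibitem[W1]{W1} T. Walpuski, {\em $G_2$-instantons, associative submanifolds and Fueter sections}, Comm. Anal. Geom. {\bf 25} (2017), 847--893.

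\bibitem[W2]{W2} T. Walpuski, {\em $Spin(7)$-instantons, Cayley submanifolds and Fueter sections}, Comm. Math. Phys. {\bf 352} (2017), 1--36.

\end{thebibliography}

\end{document}
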